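\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\vp}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ov}{\operatorname{ov}}

\begin{document}

\title{On the Closed Ideals of $L(X)$ for Subspaces $X$ of $\ell_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an $\cL_1$-subspace of $\ell_1$, not isomorphic to $\ell_1$, on which every operator is a multiple of the identity plus an operator factoring through $\ell_1$. The scalars can be replaced by any unital Banach algebra which is finite dimensional or isomorphic to $\ell_1$. This gives subspaces of $\ell_1$ with a basis whose closed operator ideals, apart from zero and the compact operators, form any prescribed finite distributive lattice.
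\end{abstract}

\maketitle

\section{Introduction}\label{S:1}

A complete list of the closed ideals of $L(X)$, the algebra of bounded operators on a Banach space $X$, is rarely available. The compact operators form the only non-trivial proper closed ideal if $X=\ell_2$, by Calkin \cite{Ca}, and if $X$ is $\ell_p$, $1\le p<\infty$, or $c_0$, by Gohberg, Markus and Feldman \cite{GMF}. There are exactly two such ideals for $(\oplus\ell_2(n))_{c_0}$ \cite{LLR} and for $(\oplus\ell_2(n))_{\ell_1}$ \cite{LSZ}.

For other classical spaces the list has turned out to be very long. Schlumprecht \cite{S} raised the number of known non-trivial proper closed subideals of $L(\ell_p,\ell_q)$, $1<p<2<q<\infty$, to seven, and with Zs\'ak \cite{SZ} he found a continuum of them. Johnson and Schechtman \cite{JS} proved that $L(L_p)$, $1<p\ne2<\infty$, has $2^{\mathfrak c}$ closed ideals. Freeman, Schlumprecht and Zs\'ak \cite{FSZ} obtained the same number for $L(\ell_p\oplus\ell_q)$. For $L_1$ see \cite{JPS} and \cite{Ac}.

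Further short lists have come from spaces built to have few operators, a subject developed by Gowers and Maurey \cite{GM}. Argyros and Haydon \cite{AH} constructed an $\cL_\infty$-space on which every operator is a scalar plus a compact operator. Their method has since produced many prescribed Calkin algebras and ideal lattices \cite{Ta,KL,Mo,LiS}. It depends on norms of Tsirelson type, and does not yield subspaces of $\ell_p$. Closer in form to our result is the non-separable space $C_0(K)$ of Koszmider and Laustsen \cite{KoL}, on which every operator is a scalar plus an operator factoring through $c_0$.

We show that operators and closed ideals can also be prescribed inside $\ell_1$. To our knowledge, $\ell_1$ and $(\oplus\ell_2(n))_{\ell_1}$ were the only infinite dimensional subspaces of $\ell_1$ whose closed operator ideals had been classified. Every infinite dimensional subspace of $\ell_1$ contains a complemented copy of $\ell_1$, so the operators factoring through $\ell_1$ cannot be avoided. We construct an $\cL_1$-subspace $X\not\simeq\ell_1$ of $\ell_1$ with
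$$L(X)=\R I\oplus\{\text{operators factoring through }\ell_1\}.$$
It is an $\cL_1$ counterpart of the Argyros--Haydon space. More generally, the quotient of $L(X)$ by these operators can be the commutant of any countable set of operators on $\ell_1$. It follows that every integer $n\ge4$, as well as $\aleph_0$, $\mathfrak c$ and $2^{\mathfrak c}$, is the number of closed ideals of $L(X)$ for a subspace $X$ of $\ell_1$ with a basis. A Banach space with $\aleph_0$ closed operator ideals was asked for in \cite[Problem 17]{FSZ}.

The main step is the construction of a surjection of $L_1$ onto $L_1$ whose kernel has few operators. Kernels of quotient maps were used as a source of $\cL_1$-spaces by Lindenstrauss \cite{Li} and by Johnson and Lindenstrauss \cite{JL}. Expansion was used in \cite{JNST} to obtain operators on $L_1$ which are bounded below on functions of small support. Our expansion comes from the Bernoulli shift of a free group. The form of the main theorem is modelled on Corner's realization of rings as endomorphism rings of abelian groups \cite{Co}.

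Section \ref{S:2} collects the known facts which we need, and explains why $\ell_1$ cannot be replaced by $\ell_p$, $1<p<\infty$. The main result (Theorem \ref{T:main}) is stated and proved in Section \ref{S:3}.

We use the following notation. Spaces are real, subspaces are closed, and ideals are two-sided. The construction works without change over the complex field. The operators from $X$ to $Y$ which factor through $\ell_p$ form a Banach space $\cF^{\ell_p}(X,Y)$ under the factorization norm. Its closure in $L(X,Y)$ is $\cJ^{\ell_p}(X,Y)$. The compact operators on $X$ are denoted by $\cK(X)$. We call $X$ an {\em $\cL_1$-space} if, for some $c$, each finite dimensional subspace of $X$ lies in one which is $c$-isomorphic to some $\ell_1(n)$.

For a measure $\lambda$ with values in $\ell_1$ or $\ell_1(d)$, we write $|\lambda|$ for its variation and $\|\lambda\|$ for the mass of $|\lambda|$. The {\em marginals} of $\lambda$ will always mean those of $|\lambda|$. Relations among countably many measures are checked pointwise, on their densities with respect to a common dominating measure. For a summable family of non-negative numbers, or of positive measures, the {\em overlap} is
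$$\ov_i(y_i)=\sum_i y_i-\bigvee_i y_i .$$
If $z_i$ are vectors with $\|z_i\|\le y_i$, then isolating an index with the largest $y_i$ gives
\begin{equation}\label{E:ov}
\sum_i\|z_i\|\le\Big\|\sum_i z_i\Big\|+2\ov_i(y_i).
\end{equation}

\section{Review of known results on subspaces of $\ell_p$, operators on $L_1$ and Bernoulli shifts}\label{S:2}

The bottom of the ideal lattice is the same for all the spaces we consider.

\begin{prop}\label{P:bottom}
Let $X$ be an infinite dimensional subspace of $\ell_1$ with a basis. Then $\cK(X)\subsetneq\cJ^{\ell_1}(X)$, and every closed ideal other than $\{0\}$ and $\cK(X)$ contains $\cJ^{\ell_1}(X)$.
\end{prop}

Indeed, a non-zero closed ideal contains the finite rank operators, and hence $\cK(X)$. If $S\in L(X)$ is not compact, then by taking differences we find a bounded sequence $(x_n)$ for which $(Sx_n)$ is bounded away from $0$ and tends to $0$ coordinatewise. A subsequence of $(Sx_n)$ is equivalent to the basis of $\ell_1$ and spans a complemented subspace of $\ell_1$. So the identity of $\ell_1$ factors through $S$. This applies in particular to $S=I$.

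It remains to understand $L(X)/\cJ^{\ell_1}(X)$. In the reflexive range the corresponding algebra cannot be small.

\begin{prop}\label{P:lp}
Let $X$ be an infinite dimensional subspace of $\ell_p$, $1<p<\infty$, with a basis. If $X\not\simeq\ell_p$, then $L(X)/\cJ^{\ell_p}(X)$ is not separable.
\end{prop}

By a theorem of Johnson and Zippin \cite{JZ}, such an $X$ is isomorphic to an $\ell_p$-sum of finite dimensional spaces $X_n$. If their identities factored uniformly through $\ell_p$, then $X$ would be isomorphic to a complemented subspace of $\ell_p$, and thus to $\ell_p$. So the factorization norms tend to infinity along an infinite set $A_0$. An idempotent in the closure of an ideal belongs to that ideal. Hence, for infinite $A\subset A_0$, the projection onto $(\oplus_{n\in A}X_n)_p$ is not in $\cJ^{\ell_p}(X)$. An uncountable almost disjoint family of such sets gives non-zero, pairwise orthogonal idempotents in the quotient. Their mutual distances are at least $1$.

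Next we recall that $X$ is an $\cL_1$-space if and only if $X^*$ is injective \cite{LR}, and that separable $\cL_1$-spaces have bases \cite{JRZ}. The following consequence is standard.

\begin{prop}\label{P:ext}
Let $Q$ be a surjection of an $L_1$-space $E$ onto an $\cL_1$-space $V$, and let $Z=\ker Q$. Then $Z$ is an $\cL_1$-space. Moreover, there is a $c$ so that every operator $S$ from $Z$ into an $L_1$-space $E'$ extends to $E$ with norm at most $c\|S\|$.
\end{prop}

Since $Z^\perp=Q^*V^*$ is injective, the restriction map $E^*\to Z^*$ has a bounded linear right inverse $R$. Thus $Z^*$ is injective. If $P$ is a norm one projection of $(E')^{**}$ onto $E'$, then $PS^{**}R^*|_E$ extends $S$. Taking $E'=\ell_1$, we also see that each member of $\cF^{\ell_1}(Z,Y)$ extends to an operator from $E$ to $Y$.

We shall describe operators on $L_1$ by measures, as in \cite{Ka}. Let $\mu$ be a non-atomic probability on a Cantor space $\Omega$, let $L_1=L_1(\mu)$, and let $N$ be $\ell_1$ or $\ell_1(d)$. The {\em kernel measure} of an operator $B:L_1\to L_1(N)$ is the $N$-valued Borel measure $\kappa$ on $\Omega^2$ determined by
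$$\kappa(U\times U')=\int_{U'}B1_U\,d\mu .$$
Its first marginal is at most $\|B\|\mu$, and its second marginal is absolutely continuous. Conversely, a measure whose first marginal is at most $c\mu$ and whose second marginal is absolutely continuous is the kernel measure of an operator of norm at most $c$.

The {\em singular part of $B$} is the part of $\kappa$ which is singular to $\mu\otimes\mu$. If it vanishes, then $B$ is {\em representable}: $Bf=\int f(s)\beta(s)\,d\mu(s)$ for a bounded measurable function $\beta$ with values in the closure of the range of $B$. By the theorem of Lewis and Stegall \cite{LS}, a representable operator $B:L_1\to Y$ factors through $\ell_1$, with factorization norm at most $2\|B\|$. Therefore an operator on a countable $\ell_1$-sum of spaces $L_1(W)$, $W\subset\Omega$, factors through $\ell_1$ if it is representable on each summand.

From now on $G$ is the free group on a countably infinite set $\Sigma$, and $\Omega=\{0,1\}^G$ carries the uniform product measure $\mu$. The group acts by $(g\omega)(x)=\omega(g^{-1}x)$, and on functions by $gf=f\circ g^{-1}$. Every $g\ne e$ acts ergodically, and almost every point has trivial stabilizer.

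Small subsets of $\Omega$ have asymptotically no more edges than a forest. This is a known consequence of entropy inequalities which go back to Bowen \cite{Bo}; see \cite{CHV,CMP,Fr}. We include a proof, which distributes entropy over the coordinates in the manner of \cite{CHV}.

\begin{prop}\label{P:small}
If $F\subset\Sigma$ is finite and $A\subset\Omega$ has measure $a\in(0,1)$, then
$$\sum_{g\in F}\mu(A\cap gA)\le a\Big(1+\frac{|F|+1}{\log(1/a)}\Big).$$
\end{prop}

\begin{proof}
By approximation we may take $A$ clopen. Fix a left invariant linear order on $G$, which exists since $G$ is free. Write $H$ for entropy and $I$ for mutual information. For a function $\zeta$ of finitely many coordinates put
$$\phi_\zeta(x)=I\big(\zeta;\omega(x)\mid \omega(y),\,y<x\big),\qquad x\in G.$$
By independence, the coordinates on which $\zeta$ does not depend contribute nothing and may be dropped from the conditioning. The chain rule therefore gives $\sum_x\phi_\zeta(x)=H(\zeta)$. Also $\phi_{(\zeta,\zeta')}\ge\max(\phi_\zeta,\phi_{\zeta'})$.

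Let $\phi=\phi_{1_A}$. By invariance of the order, $\phi_{1_{gA}}(x)=\phi(g^{-1}x)$. Thus
$$I(1_A;1_{gA})=H(1_A)+H(1_{gA})-H(1_A,1_{gA})\le\sum_x\min\big(\phi(x),\phi(g^{-1}x)\big).$$
The pairs $\{x,g^{-1}x\}$, with $x\in G$ and $g\in\Sigma$, are the distinct edges of a tree. Assigning each edge to its endpoint farther from $e$, we get
$$\sum_{g\in F}I(1_A;1_{gA})\le\sum_x\phi(x)=H(1_A)\le a\log(1/a)+a.$$
Let $c=\mu(A\cap gA)$. Of the four terms which define $I(1_A;1_{gA})$, one is $c\log(1/a)+c\log(c/a)$. Apply $p\log(p/q)\ge p-q$ to $c\log(c/a)$ and to the other three terms. This gives $I(1_A;1_{gA})\ge c\log(1/a)-a$, and the claim follows.
\end{proof}

\section{Subspaces of $\ell_1$ with prescribed closed ideals}\label{S:3}

By a {\em system} we mean a space $M$, equal to $\ell_1$ or to some $\ell_1(d)$, together with a sequence $(u_r)_{r\in\N}$ of contractions on $M$. If $N$ is a second system, with contractions $(v_r)$, we put
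$$\Hom(M,N)=\{b\in L(M,N): bu_r=v_rb\text{ for all }r\in\N\}.$$

\begin{thm}\label{T:main}
To each system $M$ one can assign an infinite dimensional $\cL_1$-subspace $X_M$ of $\ell_1$, with a basis, so that the following holds. There are bounded linear surjections
$$\pi:L(X_M,X_N)\to\Hom(M,N),$$
which preserve identities and compositions, and $\pi(S)=0$ if and only if $S$ factors through $\ell_1$.
\end{thm}

In particular $\cF^{\ell_1}(X_M)$ is closed. By Proposition \ref{P:bottom}, the following diagram shows all closed ideals of $L(X_M)$. A double arrow points to a unique immediate successor.
$$\boxed{\{0\}}\Longrightarrow\boxed{\cK(X_M)}\Longrightarrow
\underbrace{\boxed{\cF^{\ell_1}(X_M)}\ \subset\ \cdots\ \subset\ \boxed{L(X_M)}}_{\pi^{-1}(\cJ),\ \cJ\text{ a closed ideal of }\Hom(M,M)}$$

\begin{cor}\label{C:main}
There are $\cL_1$-subspaces $X$ of $\ell_1$, with a basis, of each of the following kinds.
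\begin{enumerate}
\item[(a)] $L(X)=\R I\oplus\cF^{\ell_1}(X)$. This algebra has exactly two non-trivial proper closed ideals. Each infinite dimensional complemented subspace of $X$ is isomorphic to $\ell_1$ or to $X$, and $X$ is isomorphic neither to $\ell_1$ nor to $X\oplus X$. There is a continuum of such spaces with the property that every operator between two different ones factors through $\ell_1$.
\item[(b)] $L(X)/\cF^{\ell_1}(X)$ is isomorphic to a given unital Banach algebra $\cA$ which, as a Banach space, is finite dimensional or isomorphic to $\ell_1$.
\item[(c)] The closed ideals other than $\{0\}$ and $\cK(X)$ form a given finite distributive lattice.
\item[(d)] The number of closed ideals of $L(X)$ is a given one of $4,5,6,\ldots$, $\aleph_0$, $\mathfrak c$, $2^{\mathfrak c}$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) Take $M=\R$, $u_1=t\in[0,1]$ and $u_r=0$ for $r>1$. Then $\Hom(M,M)=\R$, while $\Hom(M,N)=\{0\}$ for different values of $t$. Since $L(X)$ has a character, $X\not\simeq X\oplus X$, and hence $X\not\simeq\ell_1$. If $X=Z_1\oplus Z_2$, then $\pi$ vanishes on one of the two projections, say that onto $Z_2$. So $Z_2$ is finite dimensional or isomorphic to $\ell_1$. Then $Z_1$ is infinite dimensional, and contains a complemented copy of $\ell_1$. Thus $Z_1\simeq Z_1\oplus Z_2=X$.

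(b) Identify $\cA$ with $\ell_1$ or $\ell_1(d)$. Let $(u_r)$ be the right multiplications by a suitably scaled sequence with dense span. The commutant consists of the left multiplications.

(c) Let $P$ be a non-empty countable ordered set, each element of which is at most some element of a fixed finite set $P_0\subset P$. We realize the lattice of down-sets of $P$. By Birkhoff's representation theorem this covers every finite distributive lattice with more than one element. For the remaining lattice take $X=\ell_1$.

We use the $\ell_1$-algebra of a graph inverse semigroup \cite{AsH}; compare \cite{DH}. Form a directed graph on $P$ with countably infinitely many edges from $v$ to $w$ whenever $v\ge w$. Let $\cA$ be the $\ell_1$-space with basis $(e_{\alpha,\beta})$, where $\alpha,\beta$ are paths of finite length $\ge0$ which start in $P_0$ and have a common endpoint. Put
$$e_{\alpha,\beta}\,e_{\beta\gamma,\delta}=e_{\alpha\gamma,\delta},\qquad
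e_{\alpha,\beta\gamma}\,e_{\beta,\delta}=e_{\alpha,\delta\gamma},$$
and let all other products be $0$. Then $\cA$ is a Banach algebra with unit $\sum_{v\in P_0}e_{v,v}$. The basis vectors whose endpoints lie in a given down-set span a closed ideal, and different down-sets give different ideals.

Conversely, let $\cJ$ be a closed ideal. If $z$ is an edge from the endpoint of $\alpha$ to that of $\gamma$, then $e_{\gamma,\delta}=e_{\gamma,\alpha z}e_{\alpha,\beta}e_{\beta z,\delta}$. So the basis vectors in $\cJ$ are those belonging to some down-set. Suppose they do not span $\cJ$. Then there is a non-zero $a=\sum a_{\gamma,\delta}e_{\gamma,\delta}\in\cJ$ which involves none of them. Choose $a_{\alpha,\beta}\ne0$ with $\alpha$ as short as possible, and let $z$ run through the loops at the endpoint of $\alpha$. If $z$ does not occur in $\alpha,\beta,\gamma,\delta$, then $e_{\alpha,\alpha z}e_{\gamma,\delta}e_{\beta z,\beta}$ vanishes unless $(\alpha,\beta)=(\gamma\alpha',\delta\alpha')$ for some path $\alpha'$. By minimality and dominated convergence,
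$$e_{\alpha,\alpha z}\,a\,e_{\beta z,\beta}\longrightarrow a_{\alpha,\beta}\,e_{\alpha,\beta}.$$
Thus $e_{\alpha,\beta}\in\cJ$, a contradiction. Now apply (b).

(d) In the proof of (c), let $P$ be a finite chain, the ordinal $\omega+1$, or an infinite antichain with a largest element adjoined. For $2^{\mathfrak c}$, let $(u_r)$ be the coordinate projections of $\ell_1$, whose commutant is $\ell_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We first construct a surjection $T_M$ between two $L_1$-spaces.

Put $k_n=50\cdot2^n$ for $n\ge1$, and $\vp=1/k_1=1/100$. Choose non-empty clopen sets $U_n\subset\Omega$ so that $U_n=\Omega$ for odd $n$, and so that each non-empty clopen set equals $U_n$ for infinitely many even $n$. Let $U_n$ depend only on the coordinates in the finite set $F_n\subset G$. Choose $d_n\in\N$ recursively so that
\begin{equation}\label{E:par}
m_n:=d_nk_n\,\mu(U_n)^{k_n-1}\ge nK_n,\qquad\text{where }K_n=3+\sum_{l<n}d_lk_l .
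\end{equation}
Let $J$ be the disjoint union of sets $J_n$ with $|J_n|=d_n$. Choose pairwise disjoint sets $\Gamma_j\subset\Sigma$, $j\in J$, as follows: for $j\in J_n$, the set $\Gamma_j$ has $k(j):=k_n$ elements, and none of these generators occurs in the reduced words of $F_n$. Fix $g_j\in\Gamma_j$, and put
$$W_j=\bigcap_{g\in\Gamma_j}g^{-1}U_n\quad(j\in J_n),\qquad
w_n=\sum_{j\in J_n}\sum_{g\in\Gamma_j}1_{gW_j}.$$
We have $gW_j=U_n\cap\bigcap_{h\in\Gamma_j\setminus\{g\}}gh^{-1}U_n$. The set $F_n$ and the sets $gh^{-1}F_n$, with $g\ne h$ in $\Gamma_j$ and $j\in J_n$, are pairwise disjoint. So $w_n$ is the product of $1_{U_n}$ and an independent binomial variable with mean $m_n$. Therefore
\begin{equation}\label{E:w}
\|w_n\|_1=m_n\mu(U_n),\qquad \|w_n/m_n-1_{U_n}\|_1\le m_n^{-1/2}\longrightarrow0 .
\end{equation}

Let $M$ be a system. For $j\in J_n$ put $u_{(j)}=u_r$ if $n=2r-1$, and $u_{(j)}=0$ if $n$ is even. Let $V_M=L_1(\Omega;M)$. Let $E_M$ be the space of families $f=(f_j)_{j\in J}$, with $f_j\in L_1(W_j;M)$, for which $\|f\|=\sum_jk(j)\|f_j\|_1<\infty$. Define
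$$T_M:E_M\to V_M,\qquad
T_Mf=\sum_{j\in J}\Big(\sum_{g\in\Gamma_j}gf_j+g_ju_{(j)}f_j\Big).$$
Then $\|T_M\|\le1+\vp$. For $x\in M$ and even $n$ with $U_n=U$, the element $(m_n^{-1}1_{W_j}x)_{j\in J_n}$ has norm $\|1_Ux\|_1$, and its image is $m_n^{-1}w_nx$. By \eqref{E:w}, the closure of the image of the unit ball of $E_M$ contains the unit ball of $V_M$. Thus $T_M$ is onto.

Put $Y_M=\ker T_M$, choose a surjection $q_M:\ell_1\to Y_M$, and let
$$X_M=\ker q_M .$$
By Proposition \ref{P:ext}, applied twice, $Y_M$ and $X_M$ are $\cL_1$-spaces. In particular $X_M$ has a basis.

An element $b\in\Hom(M,N)$ acts pointwise on $E_M$ and on $V_M$. We denote both operators by $\hat b$. Since $T_N\hat b=\hat bT_M$, we have $\hat b(Y_M)\subset Y_N$. We shall prove the following three statements.
\begin{enumerate}
\item[(A)] Every operator from $E_M$ to $Y_N$ factors through $\ell_1$.
\item[(B)] If $b\in\Hom(M,N)$ and $\hat b=T_NC$ with $C\in L(V_M,E_N)$, then $b=0$.
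\item[(C)] If $A\in L(E_M,E_N)$ and $B\in L(V_M,V_N)$ satisfy $T_NA=BT_M$, then $B=\hat b+T_NC$ for some $b\in\Hom(M,N)$ and $C\in L(V_M,E_N)$.
\end{enumerate}
Granting them, we first show that
\begin{equation}\label{E:Y}
L(Y_M,Y_N)=\{\hat b|_{Y_M}:b\in\Hom(M,N)\}\oplus\cF^{\ell_1}(Y_M,Y_N).
\end{equation}
An operator $S:Y_M\to Y_N$ extends to some $A:E_M\to E_N$, by Proposition \ref{P:ext}. Then $T_NA=BT_M$ for some $B$. Take $b$ and $C$ from (C). The operator $A-\hat b-CT_M$ maps $E_M$ into $Y_N$, and agrees with $S-\hat b$ on $Y_M$. By (A), $S-\hat b$ factors through $\ell_1$.

If $\hat b|_{Y_M}$ factors through $\ell_1$, it extends to some $R:E_M\to Y_N$. Then $\hat b-R=CT_M$ for some $C$. Applying $T_N$ gives $\hat b=T_NC$ on $V_M$, so $b=0$ by (B). This proves \eqref{E:Y} and shows that $S$ determines $b$. By the open mapping theorem, $S\mapsto b$ is bounded.

Now let $S\in L(X_M,X_N)$. By Proposition \ref{P:ext} it extends to $\tilde S\in L(\ell_1)$, with $\|\tilde S\|\le c\|S\|$. There is an $S'\in L(Y_M,Y_N)$ with $q_N\tilde S=S'q_M$. Let $\pi(S)$ be the element $b$ which \eqref{E:Y} assigns to $S'$. Two extensions of $S$ differ by $Cq_M$ for some $C:Y_M\to\ell_1$. The corresponding operators $S'$ then differ by $q_NC\in\cF^{\ell_1}(Y_M,Y_N)$. Hence $\pi$ is well defined. It is bounded and linear, and it preserves identities and compositions. It is onto, because $\hat bq_M$ lifts through $q_N$.

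If $S$ factors through $\ell_1$, we can choose $\tilde S$ with values in $X_N$, so $\pi(S)=0$. Conversely, if $\pi(S)=0$, then $S'$ factors through $\ell_1$, and so $S'=q_NC$ for some $C:Y_M\to\ell_1$. Then $\tilde S-Cq_M$ maps $\ell_1$ into $X_N$ and extends $S$. Thus $S$ factors through $\ell_1$. Finally, $X_M$ is infinite dimensional because $\pi(I)\ne0$.

It remains to prove (A), (B) and (C). They depend on properties of singular measures on $\Omega^2$, which we now develop separately.
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{defn}
Fix a system $N$, with contractions $(v_r)$. Let $\cS$ be the Banach space of $N$-valued measures of bounded variation on $\Omega^2$ which are singular to $\mu\otimes\mu$ and have absolutely continuous marginals. Let $\cS_+$ be the cone of finite positive scalar measures with these two properties. We call a measure {\em dominated} if its first marginal is at most a multiple of $\mu$.

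For $g\in G$, let $g\lambda$ be the image of $\lambda$ under $(s,t)\mapsto(s,gt)$. Let $\lambda g$ be its image under $(s,t)\mapsto(g^{-1}s,t)$. For $f\in L_1(N)$, let $\Delta_f\in\cS$ be the image of $f\mu$ under $s\mapsto(s,s)$.

Let $\cE$ be the Banach space of families $\alpha=(\alpha_j)_{j\in J}$ in $\cS$, with $\alpha_j$ carried by $\Omega\times W_j$, for which $\|\alpha\|=\sum_jk(j)\|\alpha_j\|<\infty$. For $\alpha\in\cE$ put
$$[\alpha]=\sum_j\sum_{g\in\Gamma_j}g|\alpha_j|,\qquad
T_0\alpha=\sum_j\sum_{g\in\Gamma_j}g\alpha_j,\qquad
T\alpha=T_0\alpha+\sum_jg_jv_{(j)}\alpha_j .$$
\end{defn}

The measure $[\alpha]$ has mass $\|\alpha\|$, and
\begin{equation}\label{E:T0}
\|T\alpha-T_0\alpha\|\le\sum_j\|\alpha_j\|\le\vp\|\alpha\|.
\end{equation}
The map $T$ commutes with the operations in the first variable, that is, with $\lambda\mapsto\lambda g$ and with multiplication by $1_{U\times\Omega}$.

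If $\lambda$ is the singular part of $B:L_1\to V_N$, then $g\lambda$ and $\lambda g$ are the singular parts of $g\circ B$ and $B\circ g$. We may view $E_N$ as a subspace of $L_1(\Omega;\ell_1)$. Then an operator $A:L_1\to E_N$ has a singular part $\alpha\in\cE$, and the singular part of $T_NA$ is $T\alpha$.

For singular measures the error term of Proposition \ref{P:small} disappears. This lets us use all the generators at once.

\begin{lem}\label{L:forest}
If $\rho\in\cS_+$, then $\sum_{g\in\Sigma}\|\rho\wedge g\rho\|\le\|\rho\|$.
\end{lem}

\begin{cor}\label{C:forest}
Let $\rho\in\cS_+$ and $\alpha\in\cE$.
\begin{enumerate}
\item[(i)] $\sum_j\|\ov_{g\in\Gamma_j}(g^{-1}\rho)\|\le\|\rho\|$ and $\sum_j\|\ov_{g\in\Gamma_j}(\rho g)\|\le\|\rho\|$.
\item[(ii)] $\big\|([\alpha]-|T\alpha|)^+\big\|\le3\vp\|\alpha\|$.
\item[(iii)] Let $Z\subset\Omega^2$ be Borel. Suppose that for each $i\in J$ and $|\alpha_i|$-almost every $(s,t)$, at most one $h\in\Gamma_i$ satisfies $(s,ht)\in Z$. Then $\|\alpha\|\le2|T\alpha|(\Omega^2\setminus Z)$.
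\end{enumerate}
In particular,
\begin{equation}\label{E:lower}
\|\alpha\|\le2\|\Delta_f+T\alpha\|\qquad\text{for all }f\in L_1(N).
\end{equation}
\end{cor}

\begin{proof}
If $(\rho_j)$ is a summable family in $\cS_+$, then Lemma \ref{L:forest}, applied to $\rho+\sum_j\rho_j$, gives
\begin{equation}\label{E:bip}
\sum_j\sum_{g\in\Gamma_j}\|\rho\wedge g\rho_j\|\le\|\rho\|+\sum_j\|\rho_j\|.
\end{equation}

For (i), let $\rho_j=\bigvee_{g\in\Gamma_j}g^{-1}\rho$ for $j$ in a finite set $J'$, and $\rho_j=0$ otherwise. Then \eqref{E:bip} reads $\sum_{j\in J'}(k(j)\|\rho\|-\|\rho_j\|)\le\|\rho\|$. This proves the first inequality. The second follows by exchanging the two variables.

For (ii), use \eqref{E:bip} with $\rho_j=|\alpha_j|$ and $\rho=\bigvee_{j,\,g\in\Gamma_j}g|\alpha_j|$. It gives
$$\|\ov_{j,\,g\in\Gamma_j}(g|\alpha_j|)\|\le\sum_j\|\alpha_j\|\le\vp\|\alpha\|.$$
Now apply \eqref{E:ov} and \eqref{E:T0}.

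In (iii) the hypothesis gives $[\alpha](Z)\le\sum_i\|\alpha_i\|\le\vp\|\alpha\|$. By (ii), $|T\alpha|(\Omega^2\setminus Z)\ge(1-4\vp)\|\alpha\|$.

The diagonal always satisfies the hypothesis of (iii). Indeed, almost every $t$ has trivial stabilizer, and the second marginals are absolutely continuous. This proves \eqref{E:lower}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:forest}]
Fix a finite $F\subset\Sigma$ and $\tau>0$. By Proposition \ref{P:small} there is a $\delta>0$ so that $\sum_{g\in F}\mu(A\cap gA)\le(1+\tau)\mu(A)$ whenever $\mu(A)\le\delta$. It is enough to show that $\sum_{g\in F}\|\rho\wedge g\rho\|\le(1+\tau)\|\rho\|$.

Choose clopen sets $Z_l\subset\Omega^2$ with $(\mu\otimes\mu)(Z_l)\to0$ and $\rho(\Omega^2\setminus Z_l)\to0$. The set of $s$ over which the section of $Z_l$ has measure greater than $\delta$ is clopen, and its measure tends to $0$. Delete these sections from $Z_l$. Since the first marginal of $\rho$ is absolutely continuous, we still have $\rho(\Omega^2\setminus Z_l)\to0$.

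By norm continuity we may therefore assume that $\rho$ is carried by $\bigcup_iP_i\times A_i$, where $(P_i)$ is a finite partition of $\Omega$ and $\mu(A_i)\le\delta$. Let $f_i$ be the density of $\rho(P_i\times\cdot)$. It vanishes off $A_i$, so
\begin{align*}
\sum_{g\in F}\|\rho\wedge g\rho\|
&\le\sum_i\sum_{g\in F}\int\min(f_i,gf_i)\,d\mu\\
&=\sum_i\int_0^\infty\sum_{g\in F}\mu\big(\{f_i>y\}\cap g\{f_i>y\}\big)\,dy
\le(1+\tau)\|\rho\|.\qedhere
\end{align*}
\end{proof}

\begin{defn}
A measure $\lambda\in\cS$ is {\em admissible} if it is dominated and
$$1_{W_j\times\Omega}\sum_{g\in\Gamma_j}\lambda g\ \in\ T\cE\qquad\text{for all even $n$ and all $j\in J_n$.}$$
\end{defn}

The admissible measures form a linear space. It contains $T\gamma$ whenever $[\gamma]$ is dominated. It also contains $\Delta_y$ for each constant function $y\in N$, since $1_{W_j\times\Omega}(\Delta_yg)=g\Delta_{1_{W_j}y}$.

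The next lemma is the heart of the proof. Suppose that a sum of $k_n$ translates of $\lambda$ equals $T\alpha$. Up to a small error, the components of $\alpha$ outside $J_n$ can be shared out among the translates. The shares are bounded by translates of a single measure whose mass does not depend on $d_n$. As $d_n$ is large, these translates are almost disjoint for most $j\in J_n$. So the equation splits into $k_n$ separate approximate equations. The components in $J_n$ affect only $\Omega\times U_n$.

\begin{lem}\label{L:local}
If $\lambda$ is admissible and $U\subset\Omega$ is clopen and non-empty, then
$$\dist(1_{U\times\Omega}\lambda,T\cE)\le|\lambda|(U\times U)+\tfrac14|\lambda|(U\times\Omega).$$
\end{lem}

\begin{proof}
Fix an even $n$ with $U_n=U$. For $i\in J_l$ define
$$\sigma_i=\begin{cases}
k_l^{-1}\sum_{h\in\Gamma_i}h^{-1}|\lambda| &\text{if }l<n,\\
0&\text{if }l=n,\\
2k_l^{-1}\ov_{h\in\Gamma_i}(h^{-1}|\lambda|)&\text{if }l>n,
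\end{cases}
\qquad\text{and put}\quad
\Lambda=|\lambda|+\sum_{i\in J}\sum_{h\in\Gamma_i}h\sigma_i .$$
By Corollary \ref{C:forest}(i), $\|\Lambda\|\le K_n\|\lambda\|$. In particular $\Lambda\in\cS_+$.

Fix $j\in J_n$ for the moment, and let $g$ range over $\Gamma_j$. Put
$$\lambda_g=1_{W_j\times\Omega}(\lambda g),\qquad\theta_j=\sum_g|\lambda_g| .$$
Choose $\alpha\in\cE$ with $T\alpha=\sum_g\lambda_g$, and let $\eta=([\alpha]-\theta_j)^+$. By Corollary \ref{C:forest},
$$\|\alpha\|\le2\|\theta_j\|,\qquad\|\eta\|\le3\vp\|\alpha\|.$$
For $h\in\Gamma_i$ put $\eta_h=(h|\alpha_i|-\theta_j)^+$. For $c\ge0$ the function $x\mapsto(x-c)^+$ is superadditive on $[0,\infty)$. Hence $\sum_i\sum_{h\in\Gamma_i}\eta_h\le\eta$. By the definition of $\eta_h$,
\begin{equation}\label{E:each}
|\alpha_i|\le\sum_gh^{-1}|\lambda|g+h^{-1}\eta_h\qquad\text{for every }h\in\Gamma_i .
\end{equation}
We claim that for $i\in J_l$ and $l\ne n$,
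\begin{equation}\label{E:dom}
|\alpha_i|\le\sum_g\sigma_ig+\frac2{k_l}\sum_{h\in\Gamma_i}h^{-1}\eta_h .
\end{equation}
For $l<n$, average \eqref{E:each} over $h$. For $l>n$, pass to densities and fix a point of $\Omega^2$. For each $g$ discard one $h$ for which the density of $h^{-1}|\lambda|g$ at this point is largest. At least $k_l-k_n\ge k_l/2$ elements of $\Gamma_i$ remain. For each $g$, the sum of the densities of $h^{-1}|\lambda|g$ over the remaining $h$ is at most their overlap. Summing \eqref{E:each} over the remaining $h$ gives \eqref{E:dom}.

For $i\notin J_n$, split $\alpha_i=\sum_g\alpha_i^g+\alpha_i'$ pointwise, in proportion to the $k_n+1$ terms on the right of \eqref{E:dom}. For $i\in J_n$, put $\alpha_i^g=0$ and $\alpha_i'=\alpha_i$. Then $\alpha^g,\alpha'\in\cE$, and
$$|\alpha_i^g|\le\sigma_ig,\qquad\sum_g\|\alpha^g\|\le\|\alpha\|.$$
For $i\in J_n$ and $h\in\Gamma_i$, the measure $h|\alpha_i|$ is carried by $\Omega\times hW_i\subset\Omega\times U$. Consequently
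$$\|\alpha'\|\le[\alpha](\Omega\times U)+2\|\eta\|\le\theta_j(\Omega\times U)+3\|\eta\|
\le\theta_j(\Omega\times U)+9\vp\|\alpha\|.$$

Let $z_g=\lambda_g-T_0\alpha^g$. Then $|z_g|\le\Lambda g$, and
$$\Big\|\sum_gz_g\Big\|=\|T\alpha-T_0\alpha+T_0\alpha'\|\le\theta_j(\Omega\times U)+10\vp\|\alpha\|.$$
We apply \eqref{E:ov} to the $z_g$ and \eqref{E:T0} to the $\alpha^g$. Since $11\vp\|\alpha\|\le\frac14\|\theta_j\|$, we obtain
\begin{equation}\label{E:split}
\sum_g\|\lambda_g-T\alpha^g\|\le\theta_j(\Omega\times U)+\tfrac14\|\theta_j\|+2\|\ov_{g\in\Gamma_j}(\Lambda g)\|.
\end{equation}

The isometry $\nu\mapsto\nu g^{-1}$ preserves $T\cE$, and takes $\lambda_g$ to $1_{gW_j\times\Omega}\lambda$. Sum \eqref{E:split} over $j\in J_n$, and apply the second inequality of Corollary \ref{C:forest}(i) to $\Lambda$, which does not depend on $j$. Regarding $w_n$ as a function of the first variable, we get
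$$\dist(w_n\lambda,T\cE)\le\int_{\Omega\times U}w_n\,d|\lambda|+\frac14\int_{\Omega^2}w_n\,d|\lambda|+2K_n\|\lambda\|.$$
Divide by $m_n$, and let $n\to\infty$ through the even integers with $U_n=U$. By \eqref{E:par}, $K_n/m_n\to0$. Since $\lambda$ is dominated, \eqref{E:w} gives $w_n/m_n\to1_{U\times\Omega}$ in $L_1(|\lambda|)$. The lemma follows.
\end{proof}

\begin{lem}\label{L:rigid}
Every admissible $\lambda$ can be written uniquely as $\Delta_f+T\gamma$, with $f\in L_1(N)$ and $\gamma\in\cE$.
\end{lem}

\begin{proof}
By \eqref{E:lower} the representation is unique, and the space $\cD$ of all measures $\Delta_f+T\gamma$ is closed in $\cS$. Suppose that $\delta=\dist(\lambda,\cD)>0$.

The elements $\gamma$ for which $[\gamma]$ is dominated are dense in $\cE$, as one sees by restricting the first variable. The part of any member of $\cS$ on the diagonal has the form $\Delta_f$. After subtracting an admissible measure $T\gamma$, we may thus assume that
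$$\lambda=\Delta_f+\lambda_0,\qquad\|\lambda_0\|<2\delta,$$
where $|\lambda_0|$ gives no mass to the diagonal.

Let $\mathcal P$ be a finite partition of $\Omega$ into non-empty clopen sets. Let $f_U\in N$ be the average of $f$ over $U\in\mathcal P$, and put $f_{\mathcal P}=\sum_U1_Uf_U$. Apply Lemma \ref{L:local} to the set $U$ and the admissible measure $\lambda-\Delta_{f_U}$. Summing over $U$ gives
\begin{align*}
\delta&\le\dist(\lambda-\Delta_{f_{\mathcal P}},T\cE)
\le\sum_{U\in\mathcal P}\dist\big(1_{U\times\Omega}(\lambda-\Delta_{f_U}),T\cE\big)\\
&\le\tfrac54\|f-f_{\mathcal P}\|_1+|\lambda_0|\Big(\bigcup_{U\in\mathcal P}U\times U\Big)+\tfrac14\|\lambda_0\|.
\end{align*}
Let $\mathcal P$ run through a refining sequence of partitions which separates points. The first two terms tend to $0$. So $\delta\le\frac14\|\lambda_0\|<\delta/2$, a contradiction.
\end{proof}

\begin{proof}[Continuation of the proof of Theorem \ref{T:main}]
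Let $(e_l)$ be the unit vector basis of $M$. Then $V_M$ is the $\ell_1$-sum of the spaces $L_1e_l$. Likewise $E_M$ is the $\ell_1$-sum of the spaces $L_1(W_j)e_l$, with their norms multiplied by $k(j)$.

(A) Restrict an operator $E_M\to Y_N$ to one summand, and extend it by zero from $L_1(W_j)$ to $L_1$. Its singular part $\alpha\in\cE$ satisfies $T\alpha=0$. By \eqref{E:lower}, $\alpha=0$. So the operator is representable on each summand, and it factors through $\ell_1$.

(B) Let $x\in M$, and let $\gamma$ be the singular part of $\varphi\mapsto C(\varphi x)$. Then $\Delta_{bx}=T\gamma$. By \eqref{E:lower}, $\gamma=0$, and hence $bx=0$.

(C) For $x\in M$, let $\lambda_x$ be the singular part of $\varphi\mapsto B(\varphi x)$. Its first marginal is at most $\|B\|\|x\|\mu$. Fix $j\in J$. Compose both sides of $BT_M=T_NA$ with the operator $L_1\to E_M$ which puts $1_{W_j}\varphi x$ in position $j$. Taking singular parts gives
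\begin{equation}\label{E:rel}
1_{W_j\times\Omega}\Big(\sum_{g\in\Gamma_j}\lambda_xg+\lambda_{u_{(j)}x}\,g_j\Big)\in T\cE .
\end{equation}
For $j\in J_n$ with $n$ even we have $u_{(j)}=0$, so $\lambda_x$ is admissible. By Lemma \ref{L:rigid},
$$\lambda_x=\Delta_{f_x}+T\gamma_x,$$
where $f_x$ and $\gamma_x$ depend linearly on $x$. Multiply this equation by $1_{U\times\Omega}$, for a Borel set $U$, and use \eqref{E:lower}. We obtain
\begin{equation}\label{E:bounds}
[\gamma_x](U\times\Omega)\le2\|B\|\|x\|\mu(U),\qquad\text{and hence}\qquad\|f_x\|_1\le5\|B\|\|x\|.
\end{equation}

We next show that $f_x$ is constant. Let $r\in\N$ and $j\in J_{2r-1}$, so that $W_j=\Omega$. By \eqref{E:rel} there is an $\alpha\in\cE$ with
\begin{equation}\label{E:diag}
\sum_{g\in\Gamma_j}\Delta_{f_x}g+\Delta_{f_{u_rx}}g_j=T\alpha .
\end{equation}
The left side is carried by $Z=\{(s,gs):s\in\Omega,\ g\in\Gamma_j\}$. Let $\Delta_a$ be the part of $\alpha_j$ on the diagonal. Write $\alpha=\alpha^0+\alpha^1$, where $\alpha^0$ has $\Delta_a$ in position $j$ and $0$ elsewhere. Then $T\alpha^0$ is carried by $Z$, and therefore so is $T\alpha^1$.

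Suppose that $t$ has trivial stabilizer, and that $(s,ht),(s,h't)\in Z$ for distinct $h,h'\in\Gamma_i$. Then $s=g^{-1}ht=g'^{-1}h't$ for some $g,g'\in\Gamma_j$, so $g^{-1}h=g'^{-1}h'$. Since $h\ne h'$ and $G$ is free, this forces $g=h$. Thus $i=j$ and $s=t$. But $|\alpha^1_j|$ gives no mass to the diagonal. So Corollary \ref{C:forest}(iii) applies to $\alpha^1$ and $Z$, and shows that $\alpha^1=0$.

We can now compare the two sides of \eqref{E:diag} on each graph $\{(s,gs):s\in\Omega\}$. For almost every $s$,
\begin{align*}
f_x(gs)&=a(s)\qquad\text{for }g\in\Gamma_j\setminus\{g_j\},\\
f_x(g_js)+f_{u_rx}(g_js)&=a(s)+v_ra(s).
\end{align*}
By the first line, $f_x$ is invariant under $g'g^{-1}$ for distinct $g,g'\in\Gamma_j\setminus\{g_j\}$. By ergodicity $f_x$ is a constant, which we call $bx$, and $a=bx$ as well. This holds for every $x$, and $b\in L(M,N)$ by \eqref{E:bounds}. The second line now reads $bu_rx=v_rbx$. Hence $b\in\Hom(M,N)$.

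By \eqref{E:bounds}, $\gamma_{e_l}$ is the kernel measure of an operator $L_1\to E_N$ of norm at most $2\|B\|$. Together these operators define $C_1\in L(V_M,E_N)$. On each summand $L_1e_l$, the operator $B-\hat b-T_NC_1$ has singular part $0$. It therefore factors through $\ell_1$. As $T_N$ is onto, the lifting property of $\ell_1$ gives $B-\hat b-T_NC_1=T_NC_2$ for some $C_2\in L(V_M,E_N)$. Thus (C) holds with $C=C_1+C_2$, and Theorem \ref{T:main} is proved.
\end{proof}

\end{document}
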